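\documentclass[english]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amstext}
\usepackage{amsthm}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{fact}[thm]{Fact}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\FP}{\mathrm{FP}}
\newcommand{\Ft}{\mathrm{F}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\ZC}{\mathcal{Z}}

\begin{document}
\title[Residually finite overgroups of type $\Ft_\infty$]{A Higman embedding theorem for residually finite groups of type $\Ft_\infty$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a finitely generated group embeds in a residually finite group of type $\Ft_\infty$ if and only if it is recursively presented and effectively residually finite. In particular, every finitely presented residually finite group is a subgroup of a residually finite group that has a classifying space with finitely many cells in each dimension. We also show that the homological version of the problem has no obstruction at all: every countable residually finite group embeds in a residually finite group of type $\FP_\infty$.
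\end{abstract}

\maketitle

\section*{Introduction}

By Higman's theorem \cite{Higman}, a finitely generated group embeds in a finitely presented group as soon as it is recursively presented. Among residually finite groups, more is needed. McKinsey's algorithm \cite{McKinsey} solves the word problem in any finitely presented residually finite group, and Kharlampovich, Myasnikov and Sapir \cite{KMS} asked whether this is the only additional constraint. Rauzy \cite{Rauzy} found another one. A finitely generated group $G$ is \emph{effectively residually finite} if some algorithm, given a word in the generators, halts exactly when this word is non-trivial in $G$, and then returns a morphism from $G$ to a finite group in which the word survives.

\begin{fact}[\cite{Rauzy}]\label{fact:necessary}
Finitely generated subgroups of finitely presented residually finite groups are recursively presented and effectively residually finite.
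\end{fact}

Rauzy constructed a residually finite group with solvable word problem which is not effectively residually finite, and he asked whether the converse of Fact \ref{fact:necessary} holds.

Finite presentability is only the second in a sequence of finiteness conditions, and each of these could impose new constraints on subgroups. A group is of \emph{type $\Ft_n$} if it has a classifying space with finite $n$-skeleton, and of \emph{type $\FP_n$} if the trivial module $\ZZ$ has a projective resolution which is finitely generated in degrees at most $n$. It is of type $\Ft_\infty$, or $\FP_\infty$, if the corresponding condition holds for all $n$. In the class of all groups, the higher embedding problems were solved very recently; see \cite{FFZ} for their history. Leary \cite{Leary} had embedded every countable group in a group of type $\FP_2$. Bartholdi and Mikhailov \cite{BM} obtained the embedding theorems for types $\Ft_n$ and $\FP_n$, with $n$ finite. Type $\Ft_\infty$ was reached in \cite{OpenAI}, and type $\FP_\infty$ in the appendix of \cite{BM}. We solve the two problems of infinite degree within the class of residually finite groups.

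\begin{thm}\label{thm:main}
For a finitely generated group $G$, the following are equivalent.
\begin{enumerate}
\item $G$ embeds in a residually finite group of type $\Ft_\infty$.
\item $G$ embeds in a finitely presented residually finite group.
\item $G$ is recursively presented and effectively residually finite.
\end{enumerate}
\end{thm}

Thus Rauzy's condition is the last obstruction, in all dimensions at once. It disappears if only homological finiteness is required.

\begin{thm}\label{thm:FP}
Every countable residually finite group embeds in a $3$-generated residually finite group of type $\FP_\infty$.
\end{thm}

\begin{cor}\label{cor:examples}
Every finitely generated linear group, and every group generated by a finite automaton, such as the first Grigorchuk group, embeds in a residually finite group of type $\Ft_\infty$. There is a residually finite group of type $\Ft_\infty$ that contains all finite groups.
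\end{cor}

Two difficulties separate these statements from the earlier ones. First, the proofs in \cite{BM,OpenAI} use an ascending HNN extension of a universal group. No such group is available here, because finitely presented residually finite groups can have arbitrarily hard word problem \cite{KMS}. Second, infinite degree cannot be reached by iterating a finite-dimensional construction finitely many times. Indeed, by a theorem of Kropholler \cite{Kropholler}, a group of type $\FP_\infty$ that is built from soluble groups through actions on finite-dimensional contractible complexes has finite rational cohomological dimension. It cannot even contain $\ZZ\wr\ZZ$.

We use instead an infinite descending \emph{tower} of finitely generated groups, each built from the ones below it by an operation that raises the finiteness degree by one. All the groups of a tower are then of type $\FP_\infty$. The operation also contracts lengths, and this forces the groups to be residually finite. The group $G$ is not placed at any single level. Its finite quotients are, and $G$ embeds diagonally. To obtain a finite presentation, we arrange for the relations of each level to be computed from those of the level above.

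Several ingredients come from earlier work. The idea of raising the finiteness degree with a flow of commuting copies of a group is due to Bartholdi and Mikhailov \cite{BM}, who build on the mitoses of \cite{BDH}; non-abelian flows were also studied in \cite{vanGent}. We carry this idea out on the right-angled $120$-cell, so as to preserve residual finiteness and to control lengths. The stable letters of Sections \ref{sec:towers} and \ref{sec:end} are modelled on Higman's rope trick, and the diagonal embedding on the generators of Grigorchuk's group \cite{Grigorchuk}. Counter machines were used to construct residually finite groups in \cite{KMS}.

Sections \ref{sec:W} and \ref{sec:raise} describe the operation that raises the finiteness degree. Towers are constructed in Section \ref{sec:towers}, where Theorem \ref{thm:FP} is proved. Section \ref{sec:machine} builds a tower that runs a counter machine, and Section \ref{sec:end} completes the proof of Theorem \ref{thm:main}.

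We write $F(Y)$ for the free group on $Y$. If $H$ is given as a quotient of a free group, $N(H)$ denotes the kernel. Virtually free groups are finitely generated, and may be finite. They are finitely presented and of type $\FP_\infty$, and their finitely generated subgroups are closed in the profinite topology \cite{Hall}. Type $\FP_1$ means finite generation, type $\FP_n$ passes to finite direct products, and a finitely presented group of type $\FP_\infty$ is of type $\Ft_\infty$ \cite[Ch.~VIII]{Brown}.

A \emph{length} on a group is a function $\ell$ with values in $\mathbb{N}$ such that $\ell(1)=0$, $\ell(g^{-1})=\ell(g)$ and $\ell(gh)\le\ell(g)+\ell(h)$. Non-trivial elements may have length zero. For a real number $n\ge0$, a morphism is \emph{$n$-faithful} if it kills no non-trivial element of length at most $n$. The following criterion is an immediate consequence of Britton's lemma, since HNN extensions of finite groups are virtually free.

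\begin{fact}\label{fact:HNN}
Consider an HNN extension of a group $K$ with finitely many stable letters. Suppose that for each finite set $\Phi\subseteq K$ there is a finite quotient of $K$ with the following properties: the isomorphisms between associated subgroups descend to isomorphisms between their images; and if $L$ is an associated subgroup or the trivial subgroup, no element of $\Phi\setminus L$ is sent into the image of $L$. Then the extension is residually finite.
\end{fact}

\section{The groups $W(H)$}\label{sec:W}

Let $\Pi$ be the compact right-angled $120$-cell in hyperbolic $4$-space, and let $\Lambda$ be its $1$-skeleton. This is a $4$-regular graph of girth $5$. Orient $\Lambda$ along an Eulerian circuit, so that two edges enter and two edges leave each vertex. For a vertex $v$, let $J_v$ be the set of the four pairs $(e,e')$ where $e$ enters $v$ and $e'$ leaves $v$. For an edge $e$ at $v$, let $J_{v,e}\subseteq J_v$ consist of the two pairs in which $e$ occurs. We make one modification: for a single edge $e$, with terminal vertex $v$, we add a new element $0$ to both $J_v$ and $J_{v,e}$. Let $J$ be the disjoint union of the sets $J_v$.

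Let $H$ be any group. Put $H_v=H^{J_v}$, and let $\delta_{v,e}(h)\in H_v$ have coordinates $h$ on $J_{v,e}$ and $1$ elsewhere. If $e,e',e''$ are distinct edges at $v$, then:
\begin{itemize}
\item[(a)] $h$ and $h'$ both occur as coordinates of $\delta_{v,e}(h)\delta_{v,e'}(h')$;
\item[(b)] if $\delta_{v,e}(h)\delta_{v,e'}(h')\delta_{v,e''}(h'')=1$, then $h=h'=h''=1$.
\end{itemize}
Indeed, neither of $J_{v,e}$ and $J_{v,e'}$ contains the other, which gives (a). For (b), the two coordinates in which the fourth edge occurs show that two of the three elements are trivial.

Let $K(H)$ be the quotient of the free product of the groups $H_v$ by the relations $\delta_{v,e}(h)=\delta_{v',e}(h)$, where $h\in H$ and $e$ is an edge joining $v$ and $v'$. Denote this common value by $\delta_e(h)$. For $j\in J$, let $\iota_j\colon H\to K(H)$ come from the inclusion of the factor of index $j$. Finally, put
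\[
W(H)=\langle K(H),\ t_j\ (j\in J\setminus\{0\})\mid t_j^{-1}\iota_j(h)t_j=\iota_0(h),\ h\in H\rangle .
\]
A morphism $H\to H'$ induces a morphism $W(H)\to W(H')$. A length $\ell$ on $H$ induces a length on $W(H)$: write an element as a product of factors $\iota_j(h)$ and $t_j^{\pm1}$, and minimize the sum of the numbers $\ell(h)$. We call this sum the \emph{weight} of the product.

\begin{prop}\label{prop:W}
The morphism $\iota_0\colon H\to W(H)$ is injective. Moreover:
\begin{enumerate}
\item If $Y$ is a finite generating set of $H$, then $W(H)$ is generated by the letters $t_j$ and $\iota_j(y)$, $y\in Y$. It is presented by $\iota_0(N(H))$ and a finite set of relators that depends only on $Y$.
\item If $H\to H'$ is $3n$-faithful, then $W(H)\to W(H')$ is $n$-faithful.
\item If $H$ is finitely generated and residually finite, so is $W(H)$.
\item If $H$ is of type $\FP_m$, with $m\ge1$, then $W(H)$ is of type $\FP_{m+1}$.
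\end{enumerate}
\end{prop}

Point (1) is clear: the commutation, edge and conjugation relations need only be imposed on generators, and all the $\iota_j$ are conjugate to $\iota_0$. Point (4) is proved in the next section. The other assertions rest on two geometric lemmas.

\begin{lem}\label{lem:complex}
The groups $H_v$ embed in $K(H)$, and $K(H)$ acts on a $\mathrm{CAT}(-1)$ complex $\XX(H)$ with strict fundamental domain $\Pi$. The stabilizer of a vertex $v$ of $\Pi$ is $H_v$, that of an edge $e$ is $\delta_e(H)$, and the other faces have trivial stabilizer. If $H$ is finite, then $K(H)$ is residually finite.
\end{lem}

\begin{proof}
The group $K(H)$ is the direct limit of a simple complex of groups over $\Pi$, with groups $H_v$ on vertices, $H$ on edges, and trivial groups on the other faces. The link of $v$ in the local development consists of all-right spherical tetrahedra, one for each element of $H_v$. Their vertices are the cosets of the four subgroups $\delta_{v,e}(H)$. By (a), two tetrahedra share at most one vertex. By (b), every triangle in the $1$-skeleton lies in one tetrahedron. So the link is a flag complex, and it is $\mathrm{CAT}(1)$ by Gromov's lemma. The complex of groups thus has curvature at most $-1$. By \cite[II.12.28]{BH} it is strictly developable, and its simply connected development $\XX(H)$ is $\mathrm{CAT}(-1)$.

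The polytope $\Pi$ is simple, so $\XX(H)$ has a cubical subdivision, with one vertex for each face $\Sigma$. The link of this vertex is the join of the complex dual to $\partial\Sigma$ and of the link of $\Sigma$ in $\XX(H)$. The first is empty, a pair of points, a pentagon, or the boundary of an icosahedron or of a $600$-cell. The second is a vertex link of $\XX(H)$, or the link of a simplex in such a link. Both are flag, so the subdivision is a $\mathrm{CAT}(0)$ cube complex. If $H$ is finite, then $K(H)$ acts properly and cocompactly on $\XX(H)$, and is therefore hyperbolic and cocompactly cubulated. By Agol's theorem \cite{Agol}, such a group is virtually special, and hence residually finite \cite{HW}.
\end{proof}

It follows that $W(H)$ is an HNN extension of $K(H)$, and that $\iota_0$ is injective. We call the translates of $\Pi$ in $\XX(H)$ \emph{chambers}.

\begin{lem}\label{lem:Dehn}
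A closed edge path of positive length in $\XX(H)$ contains either a backtrack, or a subpath with at least three edges that lies in one chamber and whose endpoints are joined in this chamber by a path with at most two edges.
\end{lem}

\begin{proof}
Assume there is no backtrack. Passing to a shortest closed subpath, we may assume that the path is an embedded loop, with a base point. Distinct chambers meet only in the $1$-skeleton. Replace each chamber by the cone on its $1$-skeleton. The resulting $2$-complex is homotopy equivalent to $\XX(H)$, so it is simply connected. The link of a cone point is $\Lambda$. The link of any other vertex is a bipartite graph, of girth at least $8$ by (a) and (b).

Take a van Kampen diagram of least area for the loop in this $2$-complex. It is a disc, and it is reduced, so the link of each interior vertex maps to a closed path without backtracking. Merge the triangles around each cone point into one polygon. We obtain a disc tiled by polygons with at least five sides, each mapped to a chamber, with at least four corners at each interior vertex. If there is only one polygon, the whole loop is the required subpath. So assume that there are several.

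Let $s_P$ be the number of sides of a polygon $P$, and $c_x$ the number of corners at a vertex $x$. Euler's formula gives
\[
\sum_P(4-s_P)+\sum_{x\text{ interior}}(4-c_x)+\sum_{x\text{ on the boundary}}(2-c_x)=4 .
\]
A boundary vertex has $c_x=1$ exactly when its corner lies between two boundary sides. Let $q_P$ be the number of corners of $P$ that are adjacent to an interior side. Then $\sum_P(4-q_P)\ge4$. Each polygon has an interior side, so $q_P\ge2$. Hence at least two polygons have $q_P\le3$. Such a polygon has at most two interior sides, and they are consecutive. Its other sides form an arc of the boundary with at least three edges. One of the two arcs obtained in this way does not have the base point in its interior, and it is the required subpath.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:W}(2)]
Let $\pi\colon H\to H'$ be $3n$-faithful, and denote the induced morphisms by $\pi$ as well. For $y\in H_v$, let $\Vert y\Vert$ be the largest length of a coordinate of $y$. We first prove the following claim.

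\emph{Let $g\in K(H)$ be a product of factors $\iota_j(h)$ of weight $p\le n$. If $\pi(g)\in H'_v$, then $g\in H_v$ and $\Vert g\Vert\le p$.}

There is a closed path $e_1,\dots,e_k$ in $\Lambda$, with successive vertices $v=v_0,\dots,v_k=v$, and there are elements $y_i\in H_{v_i}$, such that
\[
g=y_0y_1\cdots y_k\quad\text{and}\quad \textstyle\sum_i\Vert y_i\Vert\le p .
\]
(Paths may cross edges in either direction.) Choose these data with $k$ minimal. We must show that $k=0$. Suppose not, and put $g_i=y_0\cdots y_{i-1}$. The edges $\pi(g_i)e_i$ form a path in $\XX(H')$, which is closed because $\pi(g)$ fixes $v$. Apply Lemma \ref{lem:Dehn}.

Suppose that the edges of indices $i$ and $i+1$ form a backtrack. Then $e_i$ and $e_{i+1}$ are the same edge of $\Lambda$, and $\pi(y_i)=\delta_{e_i}(\pi(h))$ for some coordinate $h$ of $y_i$. The coordinates of $y_i\delta_{e_i}(h)^{-1}$ have length at most $2n$ and are killed by $\pi$, so $y_i=\delta_{e_i}(h)$. We may thus delete the two edges, and replace $y_{i-1},y_i,y_{i+1}$ by their product in $H_{v_{i-1}}$. This contradicts the minimality of $k$.

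Otherwise there is no backtrack, and the edges of indices $r,\dots,s$, with $s\ge r+2$, form a subpath as in the lemma. For $r\le i\le s$, its chamber can be written $\pi(g_i)\delta_{e_i}(h_i')\Pi$ with $h_i'\in H'$. Hence, for $r\le i<s$, the edges $e_i$ and $e_{i+1}$ are distinct, and
\[
\pi(y_i)=\delta_{e_i}(h'_i)\,\delta_{e_{i+1}}(h'_{i+1})^{-1}.
\]
By (a), $h_i'=\pi(h_i)$, where $h_i$ is a coordinate of $y_i$ for $i<s$, and $h_s^{-1}$ is a coordinate of $y_{s-1}$. Since $\pi$ is $3n$-faithful, we get $y_i=\delta_{e_i}(h_i)\delta_{e_{i+1}}(h_{i+1})^{-1}$ in $H_{v_i}$. Therefore
\[
y_{r-1}y_r\cdots y_s=\bigl(y_{r-1}\delta_{e_r}(h_r)\bigr)\bigl(\delta_{e_s}(h_s)^{-1}y_s\bigr),
\]
where the two factors lie in $H_{v_{r-1}}$ and $H_{v_s}$. Replace $e_r,\dots,e_s$ by a path with at most two edges. Place these two factors at its ends, multiplying them if the path is empty, and place $1$ at its middle vertex if it has one. The sum of the norms does not increase, because $\ell(h_r)+\ell(h_s)\le\Vert y_r\Vert+\Vert y_{s-1}\Vert$ and $r\ne s-1$. This contradicts minimality again, and proves the claim.

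Now let an element of length at most $n$ in $W(H)$ be killed by $\pi$. Write it as a product of weight at most $n$, with as few stable letters as possible. Suppose that a stable letter occurs. By Britton's lemma in $W(H')$, there is a subproduct $t_j^{-1}gt_j$ with $\pi(g)\in\iota_j(H')$, or a subproduct $t_jgt_j^{-1}$ with $\pi(g)\in\iota_0(H')$, where $g$ contains no stable letter. By the claim, $g$ lies in the corresponding group $H_v$, and its coordinates have length at most its weight. All of them but one are killed by $\pi$, and so are trivial. The subproduct can thus be replaced by a single factor $\iota_0(h)$ or $\iota_j(h)$ without increasing the weight, a contradiction. So no stable letter occurs. By the claim, our element lies in some $H_v$ and has norm at most $n$. Hence it is trivial.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:W}(3)]
If $H$ is finite, then $W(H)$ is an HNN extension of a residually finite group along finite subgroups, and Fact \ref{fact:HNN} applies. In general, give $H$ a word length. For every $n$ there is a $3n$-faithful morphism from $H$ onto a finite group $H'$. By (2), every non-trivial element of $W(H)$ survives in one of the groups $W(H')$.
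\end{proof}

\section{Finiteness properties of $W(H)$}\label{sec:raise}

This section adapts the arguments of \cite{BM}. Fix $m\ge1$. For a group $A$ of type $\FP_m$, take a free resolution $F_*$ of $\ZZ$ over $\ZZ A$ which is finitely generated in degrees at most $m$. Let $\ZC(A)=\partial F_{m+1}$ be its module of $m$-cycles. Then $A$ is of type $\FP_{m+1}$ if and only if $\ZC(A)$ is finitely generated \cite[VIII.4.3]{Brown}.

A morphism $f\colon A\to B$ between groups of type $\FP_m$ lifts to an $f$-equivariant chain map between the resolutions. This gives $f_\sharp\colon \ZC(A)\to \ZC(B)$, which sends finitely generated submodules into finitely generated submodules. For additive maps $\xi,\xi'$ with values in $\ZC(B)$, write $\xi\approx\xi'$ if the image of $\xi-\xi'$ is contained in a finitely generated submodule. Two lifts of $f$ are related by an equivariant chain homotopy $\kappa$. On cycles they differ by $\partial\kappa$, and $\partial\kappa(F_m)$ lies in a finitely generated submodule. So $f_\sharp$ is well defined up to $\approx$, and $(gf)_\sharp\approx g_\sharp f_\sharp$. Applying this to identity morphisms shows that relations of the form $\approx$ between sums of maps $f_\sharp$ do not depend on the resolutions.

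Call $f$ \emph{negligible} if $f_\sharp\approx0$. Trivial morphisms are negligible, and so is any composite with a negligible factor. The group $A$ is of type $\FP_{m+1}$ if and only if its identity is negligible.

\begin{lem}\label{lem:product}
Let $A=A_1\times\dots\times A_k$, where each factor is of type $\FP_m$, and let $\varepsilon_i\colon A\to A$ be the projection on the $i$-th factor. Then $\mathrm{id}_\sharp\approx\sum_i(\varepsilon_i)_\sharp$.
\end{lem}

\begin{proof}
By induction we may assume that $k=2$. Take resolutions $F_*$ and $F'_*$ for the factors, with $F_0=\ZZ A_1$ and $F'_0=\ZZ A_2$, and use $F_*\otimes F'_*$ for $A$. Lift $\varepsilon_1$ by $x\otimes y\mapsto x\otimes\mathrm{aug}(y)1$, where the augmentation is zero in positive degrees, and lift $\varepsilon_2$ symmetrically. Let $M$ be the sum of the modules $\partial(F_p\otimes F'_q)$ with $p,q\ge1$ and $p+q=m+1$. It is finitely generated, and
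\[
\ZC(A)=M+\ZC(A_1)\otimes F'_0+F_0\otimes \ZC(A_2).
\]
Both lifts vanish on $M$. For $z\in \ZC(A_1)$ and $g\in A_2$, the map $\mathrm{id}-(\varepsilon_1)_\sharp-(\varepsilon_2)_\sharp$ sends $z\otimes g$ to $z\otimes(g-1)$. This equals $\pm\partial(z\otimes y)$, where $y\in F_1'$ satisfies $\partial y=g-1$, so it lies in $M$. The third summand is treated in the same way.
\end{proof}

\begin{lem}\label{lem:action}
Let $A$ act cellularly on a contractible complex, with finitely many orbits of cells. Suppose that each cell stabilizer fixes its cell pointwise and is of type $\FP_m$. Then $A$ is of type $\FP_m$. A morphism from $A$ to a group of type $\FP_m$ is negligible if its restrictions to the stabilizers $A_v$ of a set of representatives of the orbits of vertices are negligible.
\end{lem}

\begin{proof}
The cellular chain modules $C_p$ are of type $\FP_m$ over $\ZZ A$, and vanish for large $p$. The exact sequences $0\to\partial C_{p+1}\to C_p\to\partial C_p\to0$, for $p\ge1$, show by descending induction that $\partial C_1$ is of type $\FP_m$. Take a free resolution $E_*$ of $\partial C_1$, finitely generated in degrees at most $m$. Let $E'_*$ be the resolution of $C_0$ obtained by inducing and summing the resolutions chosen for the groups $A_v$. Lift the inclusion $\partial C_1\to C_0$ to a chain map $E_*\to E'_*$. Its mapping cone is a free resolution of $\ZZ$, with $E'_n\oplus E_{n-1}$ in degree $n$. So $A$ is of type $\FP_m$. Moreover, $\ZC(A)$ is generated by the images of the modules $\ZC(A_v)$ and by the boundary of the finitely generated module $E_m$. The second assertion follows.
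\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:W}(4)]
Lemma \ref{lem:action}, applied to $\XX(H)$ and then to the Bass--Serre tree, shows that $K(H)$ and $W(H)$ are of type $\FP_m$. Regard $\iota_j$ and $\delta_e$ as morphisms to $W(H)$. If $e$ goes from $v$ to $v'$, Lemma \ref{lem:product} gives
\[
\sum_{j\in J_{v,e}}(\iota_j)_\sharp\approx(\delta_e)_\sharp\approx\sum_{j\in J_{v',e}}(\iota_j)_\sharp .
\]
Sum these relations over all edges. Each index $j\ne0$ occurs once on each side, while $0$ occurs only on the right. So $\iota_0$ is negligible. Then so is every $\iota_j$, being conjugate to $\iota_0$. By Lemma \ref{lem:product}, the inclusions $H_v\to W(H)$ are negligible. By Lemma \ref{lem:action}, so is the inclusion of $K(H)$, and then so is the identity of $W(H)$.
\end{proof}

\section{Towers}\label{sec:towers}

A \emph{scheme} consists of a finite non-empty alphabet $I$, finite sets $X\subseteq Z$, a disjoint copy $S=\{s_x\}$ of $X$, and a finite list of \emph{rules} $\beta_1,\dots,\beta_d$. The rule $\beta_k$ is a morphism defined on $F(Z_k)$, for some subset $Z_k\subseteq Z$. It has a \emph{target}, which is either one of the symbols $Q$ and $P$, or a letter $i\in I$. It takes values in $F(S)$ if its target is $P$, and in $F(Z)$ otherwise.

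A \emph{system} for this scheme assigns to each word $w\in I^*$ two quotients $H_w$ and $Q_w$ of $F(Z)$, and a quotient $P_w$ of $F(S)$, subject to three conditions.
\begin{itemize}
\item[(S1)] The groups $H_w$ and $Q_w$ are virtually free.
\item[(S2)] Each rule $\beta_k$ induces a morphism from the subgroup $\langle Z_k\rangle$ of $H_w$ to $Q_w$, $P_w$ or $H_{wi}$, according to whether its target is $Q$, $P$ or $i$.
\item[(S3)] We have $N(P_w)\subseteq N(P_{wi})$ for all $i\in I$, and $s_x\mapsto x$ defines a morphism $P_w\to Q_w$. Every non-trivial element of $P_w$ has a non-trivial image in $Q_{wu}$ for some $u\in I^*$.
\end{itemize}

Fix a scheme and a system. Let $\Omega$ be the free group on $\{a,b,t\}\sqcup Z\sqcup S$. In any quotient of $\Omega$, the \emph{length} of an element is the least number of letters $a^{\pm1},b^{\pm1},t^{\pm1}$ in a word that represents it. Thus the letters of $Z$ and $S$ have length zero.

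We first construct one level of a tower. Let $w\in I^*$, and let $E=(E_i)_{i\in I}$ be a family of quotients of $\Omega$ such that $N(E_i)$ contains $N(H_{wi})$ and $N(P_{wi})$. Put
\[
D=Q_w\times\prod_{i\in I}E_i,\qquad B=W(D),\qquad V=H_w*F(a,b),
\]
and identify $D$ with $\iota_0(D)\le B$. By (S3), the elements $\hat s_x=(x,(s_x)_{i\in I})$ of $D$ satisfy the relations of $P_w$. We therefore have morphisms from $Q_w$, from $P_w$ and from each $H_{wi}$ to $D$, the last one through the factor $E_i$. By (S2), each rule defines a morphism $\beta_k\colon\langle Z_k\rangle\to D$.

The group $D$ is generated by one copy of $Z$ and $|I|$ copies of the basis of $\Omega$. Let $y_1,\dots,y_q$ be the corresponding generators of $B$, as in Proposition \ref{prop:W}(1). The indexing of this list depends only on the scheme. Let $L\le V$ be generated by the elements and subgroups
\[
a_k=b^ka^{12}b^{-k}\quad(1\le k\le q),\qquad b^{-k}\langle Z_k\rangle b^k\quad(1\le k\le d).
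\]
The kernel of the retraction $V\to\langle b\rangle$ is the free product of the conjugates of $\langle a\rangle$ and of $H_w$ by powers of $b$. So $L$ is the free product of the groups $\langle a_k\rangle$ and $b^{-k}\langle Z_k\rangle b^k$. We can define $\varphi\colon L\to B$ by $\varphi(a_k)=y_k$ and $\varphi(b^{-k}hb^k)=\beta_k(h)$. Consider the HNN extension
\[
T_w(E)=\langle B\times V,\ t\mid t^{-1}lt=\varphi(l)\,l,\ l\in L\rangle .
\]
Its associated subgroups are $1\times L$ and the graph of $\varphi$. Since $y_k=t^{-1}a_kta_k^{-1}$, it is generated by $a$, $b$, $t$ and $Z\subseteq H_w$. We regard it as a quotient of $\Omega$ by sending $s_x$ to $\hat s_x$.

Let $\nu\colon F(Z)\to\Omega$ send each generator of $Q_w$ to the word $t^{-1}a_kta_k^{-1}$ that represents it in $D\le B$. Define $\sigma_i\colon\Omega\to\Omega$ in the same way from the generators of $E_i$. Let $\hat\beta_k\colon F(Z_k)\to\Omega$ be $\nu\beta_k$, $\beta_k$ or $\sigma_i\beta_k$, according to whether the target is $Q$, $P$ or $i$. These morphisms depend only on the scheme. In $T_w(E)$ we have
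\begin{align}
t^{-1}b^{-k}hb^kt&=\hat\beta_k(h)\,b^{-k}hb^k&&\text{for }h\in F(Z_k),\label{eq:rule}\\
r(S)&=\nu(r)\prod_{i\in I}\sigma_i(r(S))&&\text{for }r\in F(X),\label{eq:spine}
\end{align}
where $r(S)$ is obtained from $r$ by replacing each $x$ by $s_x$.

There is a finite set $R\subseteq\Omega$, \emph{depending only on the scheme}, such that $T_w(E)$ is presented by
\begin{equation}\label{eq:pres}
R\ \cup\ N(H_w)\ \cup\ \nu(N(Q_w))\ \cup\ \bigcup_{i\in I}\sigma_i(N(E_i)).
\end{equation}
To obtain $R$, take the finite set of Proposition \ref{prop:W}(1), the commutation relations between generators of distinct factors of $D$ and of $B\times V$, and the relations \eqref{eq:rule} and \eqref{eq:spine} for $h\in Z_k$ and $r\in X$. Then substitute $t^{-1}a_kta_k^{-1}$ for $y_k$.

\begin{lem}\label{lem:step}
Let $E$ be as above.
\begin{enumerate}
\item If all the $E_i$ are of type $\FP_m$, with $m\ge1$, then $T_w(E)$ is of type $\FP_{m+1}$.
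\item If all the $E_i$ are residually finite, so is $T_w(E)$.
\item If $E_i\to\bar E_i$ is an $n$-faithful quotient map for each $i$, then the natural map $T_w(E)\to T_w(\bar E)$ is $2n$-faithful.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The groups $Q_w$, $V$ and $L$ are virtually free. So $D$ is of type $\FP_m$, and $B\times V$ is of type $\FP_{m+1}$ by Proposition \ref{prop:W}(4). Apply Lemma \ref{lem:action}, in degree $m+1$, to the Bass--Serre tree.

(2) The group $B$ is residually finite by Proposition \ref{prop:W}(3). Let $\Phi\subseteq B\times V$ be finite. For $(h,g)\in\Phi$, consider the element $h$, and also $h\varphi(g)^{-1}$ when $g\in L$. Choose a finite quotient $B_1$ of $B$ in which all the non-trivial elements of this list survive. The kernel $L_0$ of $L\to B\to B_1$ has finite index in $L$. Both $L$ and $L_0$ are finitely generated, hence closed in the profinite topology of $V$. So there is a normal subgroup $V_0$ of finite index in $V$ such that $V_0\cap L\subseteq L_0$, and such that, for $(h,g)\in\Phi$, we have $g\notin V_0$ if $g\ne1$, and $g\notin LV_0$ if $g\notin L$. Then $\varphi$ descends to a morphism from $LV_0/V_0$ to $B_1$, and the quotient $B_1\times V/V_0$ satisfies the hypothesis of Fact \ref{fact:HNN}.

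(3) Define the length of an element of $D$ as the largest length of its coordinates in the groups $E_i$. Let $\ell_B$ be the induced length on $B$. Write $\bar D$ and $\bar B$ for the groups built from $\bar E$. The map $D\to\bar D$ is $n$-faithful, so $B\to\bar B$ is $\frac n3$-faithful by Proposition \ref{prop:W}(2).

For $g\in V$, let $\ell_V(g)$ be the least number of letters $a^{\pm1}$ in a word representing $g$. Let $l\in L$, and suppose that its normal form contains $p$ letters $a_k^{\pm1}$. The free product decomposition above shows that $\ell_V(l)=12p$. On the other hand $\ell_B(\varphi(l))\le p$, because $\ell_B(y_k)\le1$ and the rules take values in elements of length zero. Consequently, for the length
\[
\Vert(h,g)\Vert=\max\{12\,\ell_B(h),\,\ell_V(g)\}
\]
on $B\times V$, the elements $(1,l)$ and $(\varphi(l),l)$ have the same length.

An element of length at most $2n$ in $T_w(E)$ is a product of letters $t^{\pm1}$ and of elements of $B\times V$ whose lengths add up to at most $2n$. Choose such a product with as few letters $t^{\pm1}$ as possible. It is reduced in the sense of Britton, since removing a pinch does not increase the total length. Let $(h,g)$ be one of its factors. Then $\ell_B(h)\le n/6$, and $\ell_B(h\varphi(g)^{-1})\le n/3$ if $g\in L$. So $(h,g)$ is trivial, or belongs to one of the associated subgroups, if and only if its image in $\bar B\times V$ does. The product therefore remains reduced in $T_w(\bar E)$, and it is non-trivial there unless it was trivial already.
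\end{proof}

We can now define the tower. For $u=i_1\cdots i_k\in I^*$, put $\sigma_u=\sigma_{i_1}\circ\dots\circ\sigma_{i_k}$. Let $\Gamma_w$ be the quotient of $\Omega$ by the relators
\begin{equation}\label{eq:tower}
\bigcup_{u\in I^*}\sigma_u\Bigl(R\cup N(H_{wu})\cup\nu(N(Q_{wu}))\cup N(P_{wu})\Bigr).
\end{equation}
The group $T_w((\Gamma_{wi})_{i\in I})$ is defined, and the relations $N(P_w)$ hold in it. Comparing \eqref{eq:pres} with \eqref{eq:tower}, we find that
\begin{equation}\label{eq:fixed}
\Gamma_w=T_w\bigl((\Gamma_{wi})_{i\in I}\bigr)
\end{equation}
as quotients of $\Omega$. In particular, $\Gamma_w$ contains $H_w$ and each $\Gamma_{wi}$.

\begin{prop}\label{prop:tower}
Each $\Gamma_w$ is residually finite and of type $\FP_\infty$, and the natural morphism $P_w\to\Gamma_w$ is injective.
\end{prop}

\begin{proof}
All the groups $\Gamma_w$ are finitely generated. If they are all of type $\FP_m$, then they are all of type $\FP_{m+1}$, by \eqref{eq:fixed} and Lemma \ref{lem:step}(1). So they are of type $\FP_\infty$.

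Let $\bar\Gamma_w$ be the largest residually finite quotient of $\Gamma_w$, and put $\Gamma'_w=T_w((\bar\Gamma_{wi})_{i\in I})$. By Lemma \ref{lem:step}(2), $\Gamma_w'$ is a residually finite quotient of $\Gamma_w$. Thus we have quotient maps
\begin{equation}\label{eq:factor}
\Gamma_w\to\bar\Gamma_w\to\Gamma_w'.
\end{equation}
The image of an element $p\in P_w$ in $\Gamma'_w$ lies in the subgroup $Q_w\times\prod_i\bar\Gamma_{wi}$, and its coordinates are the images of $p$ in these factors. By induction on the length of $u$, if $p$ survives in $Q_{wu}$, then it survives in $\Gamma_w'$. By (S3), the map $P_w\to\Gamma'_w$ is therefore injective.

An element of length zero in $\Gamma_w$ is a word in $S$ and $Z$. So it is the product of the image in $B$ of some $p\in P_w$ and of some $h\in H_w\le V$. If it dies in $\Gamma_w'$, then $h=1$, and so $p=1$. Hence all the maps $\Gamma_w\to\bar\Gamma_w$ are $0$-faithful. Lengths are integers, so these maps are $\frac12$-faithful. Finally, if they are all $n$-faithful, then they are all $2n$-faithful, by Lemma \ref{lem:step}(3) and \eqref{eq:factor}. It follows that they are injective.
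\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:FP}]
Wilson \cite{Wilson} proved that every countable residually finite group embeds in a finitely generated residually finite group. So let $G$ be residually finite, with a finite generating set $X$. Choose a descending chain $(G_n)_{n\ge0}$ of normal subgroups of finite index, with trivial intersection. Take the scheme in which $I$ has one letter, $Z=X$, and there are no rules. The groups $H_w=1$, $Q_w=G/G_{|w|}$ and $P_w=G$ form a system. By Proposition \ref{prop:tower}, the group $\Gamma_\varnothing$ attached to the empty word has the required properties. It is generated by $a$, $b$ and $t$.
\end{proof}

Every scheme has a \emph{free system}, in which $H_w=Q_w=F(Z)$ and $P_w=F(S)$. In its tower, all the groups are equal to
\begin{equation}\label{eq:A}
A=\langle a,b,t,Z,S\mid\sigma_u(R),\ u\in I^*\rangle .
\end{equation}
Thus $A$ is residually finite and of type $\FP_\infty$. The identities \eqref{eq:rule} and \eqref{eq:spine} hold in $A$, and each $\sigma_i$ induces an endomorphism of $A$. Every group of every tower for this scheme is a quotient of $A$.

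\section{Construction in the symmetric groups}\label{sec:machine}

\begin{prop}\label{prop:machine}
Let $G$ be a finitely generated group which is recursively presented and effectively residually finite. There are a scheme and a system with $P_\varnothing\cong G$ such that $\Gamma_\varnothing$ is obtained from $A$ by adding finitely many relations. Moreover, $\Gamma_\varnothing$ contains all finite groups.
\end{prop}

The proof takes up this section. The letters of $I$ will be the possible steps of a machine, and a word $w$ will be a guess at the beginning of its run. A correct guess gives a group $H_w$ that records the configuration of the machine. A wrong guess makes the finite part of this group collapse.

\subsection*{The machine}
Let $X$ be a finite non-empty generating set of $G$. By hypothesis there is a computable sequence $(\psi_k,r_k)_{k\ge1}$, where $\psi_k$ is a morphism from $G$ to a finite symmetric group and $r_k\in N(G)$, with two properties. Every element of $N(G)$ occurs infinitely often among the $r_k$, and every non-trivial element of $G$ survives under infinitely many $\psi_k$. We view all permutations as finitely supported permutations of $\{1,2,\dots\}$, composed from right to left.

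Our machine has finitely many counters, with values in $\mathbb{N}$. It also has registers $x$ and $\tilde x$, for $x\in X$, that hold permutations, and registers $v$ and $\tilde v$ that hold elements of $F(X)$. Initially the counters are zero and the registers hold the identity. The \emph{commands} are:
\begin{itemize}
\item increase or decrease a counter by one;
\item multiply one register $\tilde x$ on the right by the transposition $(k+1\ \ k+2)$, where $k$ is the value of the first counter;
\item multiply $\tilde v$ on the right by an element of $X^{\pm1}$;
\item exchange the contents of $x$ and $\tilde x$ for all $x\in X$, and of $v$ and $\tilde v$.
\end{itemize}
A program is a finite directed graph whose vertices, the \emph{instructions}, are numbered from $1$. Each instruction has either one outgoing edge, labelled by a command, or two outgoing edges, labelled by the conditions that some given counter is zero, respectively non-zero. The run starts at instruction $1$.

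Counter machines compute all recursive functions \cite{Minsky}. So there is a program that runs forever, never decreases an empty counter, and is such that, just after the $k$-th exchange, each register $x$ holds $\psi_k(x)$ and $v$ holds $r_k$. Indeed, the required sequence of multiplications and exchanges is computable. Note that, \emph{at all times}, the registers $x$ define a morphism from $G$, and $v$ holds an element of $N(G)$.

Let $I$ be the set of edges of this program. Call $w\in I^*$ \emph{live} if it is an initial segment of the run, and \emph{dead} otherwise.

\subsection*{States}
Let $X'=\{x'\}$ be a copy of $X$. We regard $v$ and $\tilde v$ as taking values in $F(X')$, and we fix $x_0\in X$. The alphabet $Z$ consists of the letters $x,\tilde x,x'$ for $x\in X$, the letters $v,\tilde v,\tau,c,o,f,g_0$, and a letter $g_j$ for the $j$-th counter, $j\ge1$. For $n\ge5$, a \emph{state of degree $n$} is a morphism $\xi\colon F(Z)\to\Sym(n)*F(X')$ such that
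\[
\tau\mapsto(1\ 2),\quad c\mapsto(1\ 2\,\cdots\,n),\quad x'\mapsto x',\quad o\mapsto1,\quad f\mapsto[(1\ 2\ 3),x_0'],
\]
which sends the letters $x$, $\tilde x$ and $g_j$ ($j\ge0$) into $\Sym(n)$, and $v,\tilde v$ into $F(X')$. States are surjective. Put $\tau_k=c^{k-1}\tau c^{1-k}$. A state of degree $n$ sends $\tau_k$ to $(k\ \ k+1)$ for $1\le k<n$. It sends $\tau_0$ to $(n\ 1)$, and $\tau_{-1}$ to $(n-1\ \ n)$.

Let $\xi^+$ be the state of degree $n+1$ that agrees with $\xi$ on all letters except $c$. Let $\gamma$ be the endomorphism of $F(Z)$ that sends $c$ to $c\tau_{-1}^{-1}$ and fixes the other letters. Then $\xi^+\gamma=\xi$.

\begin{lem}\label{lem:grow}
The kernel of $\xi^+$ is the normal closure of $\gamma(\ker\xi)$ and of the set
\[
C=\bigl\{\tau_{-1}^2,\ \ (\gamma(\tau_{-1})\,\tau_{-1})^3,\ \ [\tau_{-1},\tau],\ \ [\tau_{-1},\gamma^2(c)]\bigr\}.
\]
\end{lem}

\begin{proof}
The state $\xi^+$ sends $\tau_{-1}$, $\gamma(\tau_{-1})$ and $\gamma^2(c)$ to $(n\ \ n+1)$, $(n-1\ \ n)$ and $(1\ 2\,\cdots\,n-1)$. So it kills $C$, as well as $\gamma(\ker\xi)$. Let $M$ be the quotient of $F(Z)$ by these relators. Then $\gamma$ induces a morphism $\Sym(n)*F(X')\to M$. Its image, together with $\tau_{-1}$, generates $M$, since $c=\gamma(c)\tau_{-1}$. The relators $C$ say that $\tau_{-1}$ has square $1$, satisfies the braid relation with the image of $(n-1\ \ n)$, and commutes with the image of $\Sym(n-1)$. By the Coxeter presentation of $\Sym(n+1)$, the morphism extends to a surjection $\Sym(n+1)*F(X')\to M$. The map induced by $\xi^+$ is a left inverse of this surjection.
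\end{proof}

Let $n_0$ be the number of instructions plus $5$. We encode the configuration of the machine after $k$ steps by a state of degree $n=n_0+k$, as follows. The letters $x,\tilde x,v,\tilde v$ are sent to the contents of the registers. The letter $g_0$ is sent to $(p\ \ p+1)$, where $p$ is the current instruction, and $g_j$ is sent to $(m+1\ \ m+2)$, where $m$ is the value of the $j$-th counter. As $m\le k$, we have $m+2<n$. Hence this state kills $g_j\tau^{-1}$ if and only if $m=0$, and it kills $[g_j,\tau_0]$ if and only if $m\ne0$.

Let $i\in I$ be an edge from instruction $p$ to instruction $p'$. The \emph{tests} of $i$ are the word $g_0\tau_p^{-1}$ and, if $i$ is labelled by a condition, the corresponding word $g_j\tau^{-1}$ or $[g_j,\tau_0]$. Let $\theta_i$ be the automorphism of $F(Z)$ that sends $g_0$ to $g_0\tau_p^{-1}\tau_{p'}$ and performs the command of $i$, if there is one. The four kinds of command are performed by
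\[
g_j\mapsto c^{\pm1}g_jc^{\mp1},\qquad \tilde x\mapsto\tilde xg_1,\qquad\tilde v\mapsto\tilde v(x')^{\pm1},
\]
and by the exchange of letters. All other letters are fixed. If $\xi$ is a state, so is $\xi\theta_i$.

Let $\xi_\varnothing$ encode the initial configuration, and put $\xi_{wi}=(\xi_w\theta_i)^+$. If $w$ is live, then $\xi_w$ encodes the configuration reached after $w$. In that case $wi$ is live if and only if $\xi_w$ kills the tests of $i$.

\subsection*{The system}
Put $\alpha_i=\gamma\theta_i^{-1}$, so that $\xi_{wi}\alpha_i=\xi_w$. Let $C_i$ be the union of $C$ and of the images under $\alpha_i$ of the tests of $i$. Define the groups $H_w$ by $N(H_\varnothing)=\ker\xi_\varnothing$ and
\begin{equation}\label{eq:next}
N(H_{wi})=\text{ the normal closure of }\ \alpha_i(N(H_w))\cup C_i .
\end{equation}
By Lemma \ref{lem:grow} and induction, $H_w$ is the quotient of $\Sym(n_0+|w|)*F(X')$, generated by $Z$ through $\xi_w$, by the elements $\xi_u(h)$, where $ui$ is a prefix of $w$ and $h$ is a test of $i$. These elements lie in the symmetric group. There are two cases.
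\begin{itemize}
\item If $w$ is live, they are all trivial. Then $H_w=\Sym(n_0+|w|)*F(X')$, and $f$ has infinite order in $H_w$.
\item If $w$ is dead, one of them is non-trivial, and its normal closure contains the alternating group. Then $H_w$ is the free product of $F(X')$ and of a group of order at most $2$, and $f=1$ in $H_w$.
\end{itemize}
If $w$ is live, put $Q_w=H_w$ and $P_w=G$, where $s_x$ stands for the generator $x$ of $G$. If $w$ is dead, put $Q_w=1$ and $P_w=1$. The rules are the following; the domain of each rule is the free group on the letters whose images are specified.
\begin{itemize}
\item[(R1)] With target $i\in I$: the morphism $\alpha_i$, and $o\mapsto h$ for each $h\in C_i$.
\item[(R2)] With target $Q$: the identity of $F(Z)$, and $f\mapsto z$ for each $z\in Z$.
\item[(R3)] With target $P$: the morphism $f\mapsto s_x$, for each $x\in X$.
\item[(R4)] With target $P$: the morphism that sends $v$ to $1$ and each $x'$ to $s_x$.
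\end{itemize}

This is a system. Condition (S1) is clear. Condition (S2) holds for (R1) by \eqref{eq:next}. For the other rules it is trivial when $w$ is dead. When $w$ is live, it holds because $\langle f\rangle$ is infinite cyclic, $\langle X',v\rangle$ is free on $X'$, and $v$ holds a relation of $G$. Condition (S3) holds because extensions of dead words are dead, the registers $x$ always define a morphism from $G$, and every non-trivial element of $G$ survives under infinitely many $\psi_k$.

\begin{proof}[Proof of Proposition \ref{prop:machine}]
The group $\Gamma_\varnothing$ contains every $H_w$, hence every finite group. Let $\Gamma'$ be the quotient of $A$ by the normal closure of $N(H_\varnothing)$. As $H_\varnothing$ is finitely presented, $\Gamma'$ is obtained from $A$ by adding finitely many relations. We show that all the relators \eqref{eq:tower} of $\Gamma_\varnothing$ are trivial in $\Gamma'$. It will follow that $\Gamma'=\Gamma_\varnothing$.

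The identity \eqref{eq:rule} holds in $A$, and so does its image under any $\sigma_u$. Therefore, for every rule $\beta_k$ and every $h\in F(Z_k)$,
\[
\sigma_u(h)=1\text{ in }\Gamma'\quad\Longrightarrow\quad\sigma_u(\hat\beta_k(h))=1\text{ in }\Gamma'.
\]
Apply this to (R1), noting that $o\in N(H_u)$. By \eqref{eq:next} and induction on $|u|$, the set $\sigma_u(N(H_u))$ is trivial in $\Gamma'$ for all $u$. Next apply it to (R2) and (R3), noting that $f\in N(H_u)$ when $u$ is dead. We find that $\sigma_u\nu(N(Q_u))$ is trivial for all $u$, and that $\sigma_u(N(P_u))$ is trivial for dead $u$.

It remains to show that $\sigma_u(r(S))=1$ in $\Gamma'$ when $u$ is live and $r\in N(G)$. Choose a live extension $w$ of $u$ after which the register $v$ holds $r$. Then $v^{-1}r(X')\in N(H_w)$, and (R4) gives $\sigma_w(r(S))=1$. For any live word $w'$, the identity \eqref{eq:spine} gives
\[
\sigma_{w'}(r(S))=\sigma_{w'}\nu(r)\prod_{i\in I}\sigma_{w'i}(r(S)).
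\]
The first factor is trivial in $\Gamma'$, because $r\in N(Q_{w'})$. So are the factors for which $w'i$ is dead. Exactly one word $w'i$ is live, and so $\sigma_{w'}(r(S))=\sigma_{w'i}(r(S))$ for this $i$. Going back along the run from $w$ to $u$, we obtain $\sigma_u(r(S))=1$.
\end{proof}

\section{Finite presentation}\label{sec:end}

The presentation \eqref{eq:A} is an endomorphic presentation in the sense of \cite{Bartholdi}. The usual way to make such a presentation finite is an ascending HNN extension, which would destroy residual finiteness here. We conjugate the group onto the graph of an endomorphism, and not onto its image.

\begin{lem}\label{lem:endo}
Let $U$ be a residually finite group of type $\FP_\infty$, with a finite generating set $Y$. Suppose that there are a finite set $R_0\subseteq F(Y)$ and endomorphisms $\eta_1,\dots,\eta_p$ of $F(Y)$ such that $N(U)$ is the smallest normal subgroup that contains $R_0$ and is invariant under all the $\eta_k$. Then $U$ embeds in a residually finite group of type $\Ft_\infty$.
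\end{lem}

\begin{proof}
Each $\eta_k$ induces an endomorphism of $U$. Let $\Delta$ be the HNN extension of $U\times U$ with stable letters $t_0,\dots,t_p$ and relations
\[
t_0^{-1}(g,1)t_0=(1,g),\qquad t_k^{-1}(g,1)t_k=(g,\eta_k(g))\qquad(g\in U,\ 1\le k\le p).
\]
By Lemma \ref{lem:action}, $\Delta$ is of type $\FP_\infty$.

Since $U$ is finitely generated and residually finite, it has a descending chain of fully invariant subgroups $U_n$ of finite index, with trivial intersection. The isomorphisms above descend to $U/U_n\times U/U_n$. A pair $(g,h)$ lies in one of the associated subgroups exactly when $h=1$, $g=1$ or $h=\eta_k(g)$, respectively. If such an equation fails in $U$, it fails in $U/U_n$ for all large $n$. By Fact \ref{fact:HNN}, $\Delta$ is residually finite.

Consider the finite presentation whose generators are two copies of $Y$ and the stable letters, and whose relations are the following: the two copies commute, $R_0$ holds in the first copy, and the relations displayed above hold for $g\in Y$. In the group it defines, the displayed relations hold for all words $g\in F(Y)$. If a word $g$ is trivial in the first copy, the relation for $t_k$ shows that $\eta_k(g)$ is trivial in the second copy. By the relation for $t_0$, the two copies satisfy the same relations. The relations of the first copy thus form a normal subgroup that contains $R_0$ and is invariant under all the $\eta_k$. So all of $N(U)$ holds in both copies, and we have a finite presentation of $\Delta$. Hence $\Delta$ is of type $\Ft_\infty$.
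\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Clearly (1) implies (2), and (2) implies (3) by Fact \ref{fact:necessary}. Assume (3), and take the scheme and the system of Proposition \ref{prop:machine}. By Proposition \ref{prop:tower}, the group $U=A\times\Gamma_\varnothing$ is residually finite, is of type $\FP_\infty$, and contains $G$. Let $\pi\colon A\to\Gamma_\varnothing$ be the quotient map. Then $U$ has the endomorphisms
\[
(g,h)\mapsto(\sigma_i(g),1)\quad(i\in I),\qquad\text{and}\qquad(g,h)\mapsto(1,\pi(g)).
\]
Generate $U$ by two copies of the basis of $\Omega$, and lift these endomorphisms to the free group in the obvious way. The lifts leave $N(U)$ invariant. Let $R_0$ consist of the commutators between the two copies, the set $R$ in the first copy, and, in the second copy, the finitely many relators that define $\Gamma_\varnothing$ as a quotient of $A$. An invariant normal subgroup containing $R_0$ contains all the sets $\sigma_u(R)$ in the first copy, and then also in the second copy. So it contains $N(U)$, and Lemma \ref{lem:endo} applies.
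\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:examples}]
A finitely generated linear group lies in $\mathrm{GL}_n(\mathcal{O})$ for a finitely generated commutative ring $\mathcal{O}$. Such a ring is finitely presented and residually finite. So its word problem is solvable, its morphisms to finite rings can be enumerated, and the group satisfies condition (3) of Theorem \ref{thm:main}. A group generated by a finite automaton has solvable word problem, and its actions on the levels of the rooted tree are computable and separate its elements. So it satisfies (3) too. Finally, the group of type $\Ft_\infty$ constructed in the proof of Theorem \ref{thm:main} contains $\Gamma_\varnothing$, and hence contains all finite groups.
\end{proof}

\end{document}
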